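# The Dirac hamiltonian with white noise mass in $d=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar Dirac operator whose mass is a white noise of fixed, small intensity. This operator is critical for scaling, and its disorder has long been predicted to be marginally irrelevant. We prove this prediction. If the noise is regularised at scale $\epsilon$ and the operator is multiplied by a constant of order $\sqrt{|\log\epsilon|}$, then it converges to the free massless Dirac operator. We also obtain the predicted logarithmic correction at the Dirac point: the number of states per unit area in $[-E,E]$ is of order $E^2\log(1/E)$.

## 1 Introduction

This article deals with the operator on $L^2(\mathbf R^2,\mathbf C^2)$ formally given by
$$\mathcal H=\mathcal H_0+\sqrt g\,\xi\,\sigma_3,\qquad \mathcal H_0=-i\sigma_1\partial_1-i\sigma_2\partial_2 ,$$
where the $\sigma_j$ are the Pauli matrices, $\xi$ is a real white noise on $\mathbf R^2$ and $g>0$.

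Dotsenko and Dotsenko [DD83] introduced this model as the continuum description of the critical Ising model with random bonds. It is also a basic model of disordered Dirac fermions [LFSG94, BSZ00]. The renormalisation group computations in these works predict that the disorder is *marginally irrelevant*. At length $R$ the effective coupling should be of order $g/(1+g\log R)$, energies should be renormalised by a factor $(1+g\log R)^{1/2}$, and the density of states should vanish like $|E|\log(1/|E|)$. These computations are perturbative and ignore the regions where the noise is atypically large.

For the Schrödinger operator $-\Delta+\xi$, constructions are available in the subcritical dimensions $d\le 3$. See Allez and Chouk [AC15], Labbé [Lab19], and Hsu and Labbé [HL26]. In $\mathcal H$, by contrast, the two terms scale in the same way, so regularity structures [Hai14] do not apply. The analogous critical case $d=4$ of $-\Delta+\xi$ was recently studied by Gabriel and Rosati [GR26] and by Deng and Shen [DS26], with a coupling that vanishes logarithmically with the regularisation.

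For random Dirac operators, localisation is known near the edges of a spectral gap [BCZ19]. On the lattice, Mahfouf [Mah25] treats random-bond Ising models whose disorder shrinks with the size of the system. To our knowledge, the above predictions on $\mathcal H$ have not been proved for any fixed $g>0$.

Let $\varrho$ be a smooth radial probability density supported in the unit disc. Put $\xi_\epsilon=\xi*\epsilon^{-2}\varrho(\cdot/\epsilon)$ and $\mathcal H_\epsilon=\mathcal H_0+\sqrt g\,\xi_\epsilon\sigma_3$. This operator is essentially self-adjoint on $C_c^\infty$ [Chr73]. For a disc $B$, let $\Psi^B_\epsilon$ be the unique $2\times2$ matrix solution of
$$(\mathcal H_0+\sqrt g\,\mathbf 1_B\xi_\epsilon\sigma_3)\Psi=0$$
that tends to the identity at infinity. We set
$$Z_\epsilon=\tfrac12\,\mathbb E\operatorname{tr}\big[(\Psi_\epsilon^{B(0,1)})^*\Psi_\epsilon^{B(0,1)}\big](0),\qquad J_\epsilon u=Z_\epsilon^{-1/2}\,\Psi_\epsilon^{B(0,|\log\epsilon|)}u .$$

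**Theorem 1.** *There exist $g_0,c,C>0$ such that the following holds for every fixed $g\in(0,g_0]$. For all $\epsilon\in(0,1)$,*
$$c\,(1+g|\log\epsilon|)^{1/2}\le Z_\epsilon\le C\,(1+g|\log\epsilon|)^{1/2}.$$
*For every $u\in C_c^\infty$ there are random, compactly supported $u_\epsilon\in H^1$ such that, in probability as $\epsilon\downarrow0$,*
$$\|u_\epsilon-J_\epsilon u\|_{L^2}+\|Z_\epsilon\mathcal H_\epsilon u_\epsilon-J_\epsilon\mathcal H_0u\|_{L^2}\to0 .\tag{1.1}$$
*Moreover, for all $u,v\in C_c^\infty$ and every bounded continuous function $F$, in probability,*
$$\langle J_\epsilon v,F(Z_\epsilon\mathcal H_\epsilon)J_\epsilon u\rangle\to\langle v,F(\mathcal H_0)u\rangle .\tag{1.2}$$

**Remark 1.1.** Taking $F=1$ shows that $J_\epsilon$ is asymptotically isometric. Taking $F(\lambda)=e^{-it\lambda}$ shows that wave packets follow the free dynamics, slowed down by the factor $Z_\epsilon$.

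Our second result concerns the operator $\mathcal H_1$, whose disorder is fixed. With $B$ the unit disc, let
$$N(E)=\pi^{-1}\,\mathbb E\operatorname{tr}\big(\mathbf 1_B\mathbf 1_{[-E,E]}(\mathcal H_1)\mathbf 1_B\big).$$

**Theorem 2.** *For every $g\in(0,g_0]$,*
$$0<\liminf_{E\downarrow0}\frac{N(E)}{E^2\log(1/E)}\le\limsup_{E\downarrow0}\frac{N(E)}{E^2\log(1/E)}<\infty .$$

The predicted decay of the effective mass is obtained in Proposition 3.2. We do not identify the leading constants, and we make no claim for large $g$ or for the lattice Ising model.

Let us describe the proofs. The plan resembles that of [Lab19]. One attaches to the noise a richer object, a *model*, against which all solutions are expanded. One then controls the Green's function in terms of the model and reads the spectral statements off the Green's function. The probabilistic input is obtained by trading a small scale for a large volume, and by moving the noise in Cameron–Martin directions.

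At criticality no finite expansion can serve as a model. We use instead the exact solution $\Psi$ together with the primitives of its squares, which form a surface $X$ in Minkowski space $\mathbf R^{2,1}$. Three facts drive the argument.

1. The surface is a globally Lipschitz function of the mass in $L^2$, with no smallness assumption. The sensitivity is governed by its area element $(\det\Psi)^2$.
2. Where the surface is nearly flat, every solution is $\Psi$ times a nearly holomorphic function.
3. Across scales, $\Psi(0)$ is a product of random matrices whose determinant barely fluctuates. Since the projected area of the surface is conserved, the growth of $\Psi$ forces the decay of $\det\Psi$, and hence of the sensitivity.

Several ingredients are borrowed. The primitive of the square of a fermion is due to Smirnov [Smi10]. The surface and the expansion against it are continuum versions of the s- and t-embeddings of Chelkak [Che24] and of Chelkak, Laslier and Russkikh [CLR23]. Random deformations of such embeddings appear in [Mah25]. Bounds for this Dirac equation with large $L^2$ potentials were obtained, by other means, in [NRT20].

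Combining large-scale regularity with sensitivity estimates is standard in homogenisation [AL87, GO11]. Our treatment of bad discs follows multiscale analysis [FS83]. For a diffusion in a critical random drift, a fixed coupling was handled in [ABK24], and products of matrices in $SL_2$ were identified in [MOW24].

### Organisation of the article

Section 2 is deterministic. Section 3 bounds the random models by induction on the scale. Section 4 estimates the Green's function and proves the two theorems.

### Notations

We identify $\mathbf R^2$ with $\mathbf C$, and write $x\cdot y=\operatorname{Re}(\bar xy)$ and $x\wedge y=\operatorname{Im}(\bar xy)$. A real $2\times 2$ matrix is a map $e\mapsto\alpha e+\beta\bar e$, and its squared norm is $|\alpha|^2+|\beta|^2$. The disc $\lambda B$ has the same centre as $B$ and $\lambda$ times its radius. We write $\operatorname{osc}_Af$ for the diameter of $f(A)$. Moments are denoted by $\|\cdot\|_{L^p(\mathbb P)}$. The letter $\theta$ denotes a small absolute constant, which may differ between statements.

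## 2 The deterministic setting

### 2.1 Solutions and models

In this section a *mass* $m$ is a real, bounded, measurable function with compact support. The operator $i(\mathcal H_0+m\sigma_3)$ preserves the real subspace $\{(\psi,-i\bar\psi)\}$, and it is the complexification of
$$\mathcal D\psi=-2i\,\partial\bar\psi+im\psi .$$
A *solution* on an open set is a function $\psi\in\bigcap_pW^{1,p}_{loc}$ with $\mathcal D\psi=0$, that is, $2\bar\partial\psi=m\bar\psi$.

By the similarity principle [Vek62, Ch. III], a solution is of the form $e^u\Phi$, with $\Phi$ holomorphic and $u$ Hölder continuous and vanishing at infinity. Together with the Fredholm alternative, this gives for every $e\in\mathbf C$ a unique solution $\psi_e$ on $\mathbf C$ that tends to $e$ at infinity. It has no zero if $e\ne0$. We write
$$\psi_e=\Psi e=\alpha e+\beta\bar e,\qquad \omega=\det\Psi=|\alpha|^2-|\beta|^2>0 ,$$
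and call $\Psi$ the *model* of $m$. The *coefficient* of a solution $\varphi$ is $f=\Psi^{-1}\varphi$.

A direct computation gives
$$d\operatorname{Re}(\varphi\varphi'dz)=(\varphi\cdot\mathcal D\varphi'+\varphi'\cdot\mathcal D\varphi)\,dx .\tag{2.1}$$
Two solutions therefore have a local primitive $h_{\varphi\varphi'}=\operatorname{Re}\int\varphi\varphi'dz$. We put $h_\varphi=h_{\varphi\varphi}$, and define the complex function $K_\varphi$ by $\operatorname{Re}(eK_\varphi)=h_{\psi_e\varphi}$ for all $e$. The surface $X=(Y,t)$ is defined, up to constants, by
$$dY=\alpha^2dz+\bar\beta^2d\bar z,\qquad dt=2\operatorname{Re}(\alpha\beta\,dz).$$
Thus $K_{\psi_e}=eY+\bar et$ and $h_{\psi_e}=\operatorname{Re}(e^2Y)+|e|^2t$. The map $Y$ has Jacobian $\omega|\Psi|^2$ and is a diffeomorphism of $\mathbf C$. We will use three facts repeatedly.

**(a)** We have $|\nabla h_\varphi|=|\varphi|^2$ and $\Delta h_\varphi=2m|\nabla h_\varphi|$. This is a linear equation with bounded drift. So $h_\varphi$ satisfies the maximum principle and the interior gradient estimate [GT01]
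$$|\varphi(x)|^2\lesssim\big(r^{-1}+\|m\|_{L^\infty(B(x,r))}\big)\operatorname{osc}_{B(x,r)}h_\varphi .\tag{2.2}$$

**(b)** The zeros of $\varphi-\psi_e$ have positive index, so $f$ is open or constant. Its values in a disc therefore lie in the convex hull of its boundary values. For a bounded solution, the same holds in the exterior of a disc, infinity included.

**(c)** We have $dK_\varphi=\alpha\varphi\,dz+\overline{\beta\varphi\,dz}$. Hence $K_\varphi$ has Jacobian $\omega|\varphi|^2$, and its local degree is at least $2$ at a zero of $\varphi\not\equiv0$.

Changing $m$ into $-m$ changes $(Y,t)$ into $(Y,-t)$. Rotating or reflecting $m$ conjugates $\Psi(0)$ by an element of $O(2)$, and $Y$ is covariant under rotations. Everything is covariant under the scaling $m\mapsto rm(r\,\cdot)$, which preserves $\|m\|_{L^2}$.

Suppose $u$ is harmonic outside the unit disc and grows at most logarithmically. Then
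$$\operatorname{osc}_{\partial B_*}u\le\tfrac14\operatorname{osc}_{\partial B(0,2)}u\tag{2.3}$$
for a disc $B_*$ centred at $0$ whose radius is a large absolute constant.

**Lemma 2.1.** *If $m$ is supported in the unit disc, then $\operatorname{osc}_{B_*}X\lesssim1$, $|\Psi|\lesssim1$ outside $B(0,2)$, and $\int_{B(0,2)}\omega^2\lesssim1$.*

*Proof.* Apply (2.3) to $h_{\psi_e}-\operatorname{Re}(e^2z)$ with $|e|=1$. The maximum principle gives $\operatorname{osc}_{B_*}h_{\psi_e}\le C+\frac14\operatorname{osc}_{B_*}h_{\psi_e}$, which is the first bound. The second follows since $\psi_e^2$ is holomorphic outside the unit disc. Finally $\omega^2\le\omega|\Psi|^2$, whose integral is the area of $Y(B(0,2))$. ∎

### 2.2 Continuity with respect to the mass

Let $m$ be supported in the unit disc. Fix $|e|=1$, and put $\psi=\psi_e$, $h=h_\psi$ and $b=2m\nabla h/|\nabla h|$. For $|x|\le2$, let $\nu_x>0$ be the Dirichlet Green's function of $-\Delta+b\cdot\nabla$ in $B_*$, viewed as a function of its second variable. It satisfies $\operatorname{div}(\nabla\nu_x+\nu_xb)=-\delta_x$.

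We can therefore define a multivalued function $\mu$ by $\nabla\mu=-i(\nabla\nu_x+\nu_xb)$. It increases by $1$ around $x$ and is monotone along $\partial B_*$. Since $b=2m\bar\psi/\psi$, the function
$$\varphi_x=(\mu+i\nu_x)\psi$$
is a multivalued solution on $B_*\setminus\{x\}$. It has a logarithmic singularity at $x$, and $\psi\wedge\varphi_x=\nu_x|\nabla h|$.

The gradient of $h$ does not vanish, and $h$ has no closed level curve. Its level curve through $x$ thus consists of two arcs $\gamma,\gamma'$ from $x$ to $\partial B_*$. On $B_*\setminus\gamma$ we choose the branch with $\mu\in[0,1]$ on $\partial B_*$.

**Lemma 2.2.** *Uniformly in $m$, $x$ and the interval $I$,*
$$\int_{B_*}\nu_x^2|\nabla h|^2\lesssim1,\qquad\int_{B_*\cap\{h\in I\}}\nu_x^2|\nabla h|^2\lesssim|I|^{1/2},\qquad \operatorname{osc}_{B_*\setminus\gamma}h_{\varphi_x}\lesssim1 .$$

*Proof.* Let $k=h_{\varphi_x\psi}$ and $w=h_{\varphi_x}$, and normalise $h,k,w$ to vanish at $x$. Write $\nu=\nu_x$ and $*dh=\operatorname{Im}(\psi^2dz)$. Then
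$$dk=\mu\,dh-\nu*\!dh,\qquad dw=(\mu^2-\nu^2)\,dh-2\mu\nu*\!dh ,$$
$$dh\wedge dk=-\nu|\nabla h|^2dx,\qquad dk\wedge dw=-\nu(\mu^2+\nu^2)|\nabla h|^2dx .$$

On $\partial B_*$ we have $\nu=0$, so $|dk|,|dw|\le|dh|$ there, and $\int_{\partial B_*}|dh|\lesssim1$ by Lemma 2.1. Along $\gamma'\cup\gamma$ the function $k$ is strictly monotone and does not depend on the branch. It therefore has opposite signs on the two arcs, and $|k|\lesssim1$ on $\partial B_*\cup\gamma\cup\gamma'$.

We apply Stokes' formula in $B_*\setminus\gamma$. The form $dw$ jumps by $2\,dk$ across $\gamma$, so
$$\int\nu^3|\nabla h|^2\le\int_{\partial B_*}|k\,dw|+\Big|\int_\gamma2k\,dk\Big|\lesssim1 .$$
Next let $\Theta(y)=\int_0^y\mathbf 1_I$. Then $\Theta(h)$ vanishes on $\gamma$, and
$$\int_{\{h\in I\}}\nu|\nabla h|^2=\Big|\int_{\partial B_*}\Theta(h)\,dk\Big|\lesssim|I| .$$
The Cauchy–Schwarz inequality gives the first two bounds.

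For the third, we work on the universal cover of $B_*\setminus\{x\}$. The function $k$ is strictly monotone along each level curve of $w$. Its sign alternates on the successive lifts of $\gamma$ and $\gamma'$, so a level curve cannot meet three consecutive lifts. A level curve issued from our sheet thus stays in a bounded number of sheets, and it accumulates at $x$ or on $\partial B_*$. On the boundary of these sheets $w$ has bounded variation, and $w\to0$ at $x$. The range of $w$ on our sheet is an interval, so its length is bounded. ∎

We use a dot for derivatives with respect to the mass.

**Proposition 2.3.** *If $\dot m$ is supported in a subset $U$ of the unit disc, then*
$$\operatorname{osc}_{B(0,2)}\dot X\lesssim W^{1/2}\|\dot m\|_{L^2},\qquad W:=\sup_{|e|=1,\ |x|\le2}\int_U(\psi_e\wedge\varphi_x)^2\lesssim1 .$$

*Proof.* We have $\Delta\dot h-b\cdot\nabla\dot h=2\dot m|\nabla h|$. The solution of this equation that vanishes on $\partial B_*$ is $u(x)=-2\int\nu_x|\nabla h|\dot m$. It is bounded by $2W^{1/2}\|\dot m\|_{L^2}$ on $B(0,2)$. By the maximum principle and (2.3),
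$$\operatorname{osc}_{B_*}(\dot h-u)\le\operatorname{osc}_{\partial B_*}\dot h\le\tfrac14\operatorname{osc}_{B_*}(\dot h-u)+\tfrac14\operatorname{osc}_{\partial B(0,2)}u .$$
This bounds $\dot h$, and three values of $e$ determine $\dot X$. The bound on $W$ is Lemma 2.2. ∎

### 2.3 Regularity of the coefficients

Let $\zeta$ be either the coordinate $z$ or the coordinate $Y$. In the next lemma, discs and holomorphy refer to $\zeta$. We say that $\Psi$ is *$\delta$-flat* on a disc $B$ of radius $r$ if
$$\operatorname{osc}_B(Y-\zeta)+\operatorname{osc}_Bt\le\delta r .$$
The choice $\zeta=Y$ will be used only once, in Subsection 3.2.

**Lemma 2.4.** *There are $\delta_0,\theta>0$ such that the following holds. Let $\Psi$ be $\delta$-flat on $B$ with $\delta\le\delta_0$. Let $\varphi=\Psi f$ be a solution on an open set $O\subset B$, with $|f|\le M$.*

*(i) If $O=B$, then*
$$\operatorname{osc}_{B/2}K_\varphi\lesssim rM,\qquad\operatorname{osc}_{B/2}h_\varphi\lesssim rM^2,\qquad\operatorname{osc}_{\theta B}f\le\theta^{0.9}\operatorname{osc}_Bf .$$

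*(ii) Put $\delta'=\delta^{1/32}$. On the set of points at distance more than $\delta'r$ from $O^c$, there is a holomorphic function $\Phi$ with $|f-\Phi|\lesssim\delta'M$. Along segments and circular arcs in this set, the increments of $K_\varphi$ and $h_\varphi$ are those of $\int\Phi\,d\zeta$ and $\operatorname{Re}\int\Phi^2d\zeta$, up to errors $O(\delta'rM)$ and $O(\delta'rM^2)$.*

By polarisation, the last statement extends to $h_{\varphi\varphi'}$.

*Proof.* We take $r=M=1$.

*Step 1.* A $C^1$ map of a disc with positive Jacobian that is uniformly close to the identity has a $C^1$ inverse on a slightly smaller disc, by degree theory. This applies to $K_{\psi_e}/e$. Since
$$d\operatorname{Re}(eK_\varphi)=\operatorname{Re}(f\,dK_{\psi_e}),$$
the function $\operatorname{Re}(eK_\varphi)$ is Lipschitz in this coordinate. This gives the first bound in (i), even on $0.8B$.

If $|e|$ is a large constant, the same argument applies to $K_{\varphi+\psi_e}/e$. We have $dh_{\varphi+\psi_e}=\operatorname{Re}((f+e)\,dK_{\varphi+\psi_e})$. Hence $h_{\varphi+\psi_e}$ has bounded oscillation on $B/2$, and so does $h_\varphi$.

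*Step 2.* If $O=B$ and $x$ is the centre of $B$, then
$$|f(x)|\lesssim\operatorname{osc}_BK_\varphi .\tag{2.4}$$
Indeed, let $e=f(x)$. If $|e|$ were much larger than $\operatorname{osc}_BK_\varphi$, then $K_{\varphi-\psi_e}$ would be close to $-e\zeta$ plus a constant. It would then have degree $1$ around its value at $x$. By (c), its local degree at $x$ is at least $2$ and its other local degrees are positive. This is a contradiction.

*Step 3.* Consider a sequence with $O=B$ and $\delta\to0$. By Step 1 on small discs, a subsequence of the maps $K_\varphi$ converges locally uniformly to a Lipschitz map $K$. For each $e$, the map $K-e\zeta$ is a limit of maps $K_{\varphi-\psi_e}$. Its winding numbers along circles are therefore nonnegative.

If $K$ were differentiable at some point with $\bar\partial K\neq0$, the choice $e=\partial K$ would give the winding number $-1$ on small circles. Hence $K$ is holomorphic. Applying (2.4) to $\varphi-\psi_{K'(x)}$ on small discs shows that $f\to K'$ locally uniformly. Thus $\operatorname{osc}_{\theta B}f\le C\theta+o(1)$. After subtracting a constant from $f$, this yields the last bound in (i).

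*Step 4.* We prove (ii). Iterating (i) gives $\operatorname{osc}_{B(x,\rho)}f\lesssim(\rho/\delta')^{1/2}$ for $\rho\ge\delta^{1/2}$, at points $x$ whose distance to $O^c$ is at least $\delta'/2$. Take $\rho=\delta^{1/2}$ and apply Step 1 to $\varphi-\psi_{f(x)}$. For $|y|\le\rho$,
$$K_\varphi(x+y)-K_\varphi(x)=f(x)y+O(\rho\,\delta^{1/5}),$$
$$h_\varphi(x+y)-h_\varphi(x)=\operatorname{Re}(f(x)^2y)+O(\rho\,\delta^{1/5}).$$
The mollification $\tilde K$ of $K_\varphi$ at scale $\rho$ thus satisfies $|\bar\partial\tilde K|+|\partial\tilde K-f|\lesssim\delta^{1/5}$.

Let $\tilde f$ be the mollification of $f$ at scale $\delta^{1/8}$. Then $|\bar\partial\tilde f|\lesssim\delta^{1/5-1/8}$ and $|f-\tilde f|\lesssim\delta'$. We obtain $\Phi$ by subtracting from $\tilde f$ the Cauchy transform of $\bar\partial\tilde f$. Summing the above increments along a path finishes the proof. ∎

### 2.4 Good discs

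For a set $U$, we write $\Psi^U$ for the model of $m\mathbf 1_U$. The absolute constant $C_0$ below is fixed in Subsection 3.2.

**Definition 2.5.** A disc $B$ of radius $r$ is *$\delta$-good* for $m$ if $\Psi^B$ is $\delta$-flat on $2B$ and every solution $\varphi=\Psi^Bf$ on $B$ satisfies
$$r\sup_{B/2}|f|^2\le C_0\operatorname{osc}_Bh_\varphi .\tag{2.5}$$

This property depends only on $m\mathbf 1_B$. If $\|m\|_\infty r\le \delta$ with $\delta$ small, then $\Psi^B=1+O(\delta)$. In that case $B$ is $O(\delta)$-good by (2.2).

Given $\theta$ and $\delta_1$, we say that $(x,\rho)$ is *clean* if every point $y$ with $\theta^2\rho\le|y-x|\le\rho/2$ lies in $D/3$ for some $\delta_1$-good disc $D$ of radius in $[\theta^2\rho/100,\theta^2\rho/10]$.

**Lemma 2.6.** *(i) Let $D$ be $\delta$-good. Let $\Psi$ be the model of a mass equal to $m$ on $D$, and suppose that $\Psi$ is $\delta$-flat on $D$. Then $\Psi=\Psi^D(\pm1+O(\delta^{1/32}))$ on $D/3$.*

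*(ii) There are $\theta,\delta_1>0$ such that, if $(x,\rho)$ is clean, every solution on $B(x,\rho)$ satisfies*
$$\operatorname{osc}_{B(x,\theta\rho)}h_\varphi\le\theta^{0.99}\operatorname{osc}_{B(x,\rho)}h_\varphi .$$
*The mass may be modified arbitrarily in $B(x,\theta^2\rho/2)$.*

*Proof.* (i) By (2.5), the coefficients of $\psi_1$ and $\psi_i$ relative to $\Psi^D$ are bounded on $D/2$. Let $\Phi_1,\Phi_i$ be their holomorphic approximations from Lemma 2.4. Flatness of $\Psi$ and Cauchy's estimates give $\Phi_1^2=1+O(\delta^{1/32})$ and $\Phi_1\Phi_i=i+O(\delta^{1/32})$ on $D/3$. The claim follows.

(ii) Normalise $\rho=1$ and $\operatorname{osc}h_\varphi=1$, and let $\delta_1\to0$. By (2.5) and Lemma 2.4, a subsequence of $h_\varphi$ converges to a harmonic function on the annulus $\theta^2<|y-x|<1/2$. This function has oscillation at most $1$, so its oscillation on the circle of radius $\theta$ is $O(\theta)$. We conclude with the maximum principle. ∎

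**Definition 2.7.** Let $m$ be supported in a disc $B$ of radius $r$. A *net disc* is a disc $B(y,\rho)$ meeting $2B$, with $\rho=10^{-j}r$, $j\ge1$, and $y\in(\rho/100)\mathbf Z^2$. We say that $B$ is *$(\delta,\eta)$-regular* if $B$ and all net discs of radius at least $\eta r/1000$ are $\delta$-good.

Assume that $B$ is regular and that $\tau=\delta^{1/32}\log(2/\eta)$ is small. Then the model $\Psi$ of $m$ has the following properties.

- **(R1)** $\Psi=\Psi^D(\pm1+O(\tau))$ on $D/3$, for each of these net discs $D$.
- **(R2)** $\Psi$ is $O(\tau)$-flat on every disc of radius at least $\eta r$.
- **(R3)** If $\eta r\le\rho\le r+\operatorname{dist}(x,B)$, every solution $\varphi=\Psi f$ on $B(x,\rho)$ satisfies $|f(x)|^2\lesssim\rho^{-1}\operatorname{osc}_{B(x,\rho)}h_\varphi$.

Indeed, (R1) follows by applying Lemma 2.6(i) along a nested chain of net discs. Then (R2) follows from Lemma 2.4(i), and (R3) from (2.5). Outside $\frac32B$ all three are immediate, since $\Psi$ is holomorphic there and $\Psi-1=O(\delta r/(r+\operatorname{dist}(\cdot,B)))$.

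The next lemma shows that an arbitrary change of the mass in a small disc is harmless.

**Lemma 2.8.** *In this setting, let $x\in B/2$ and $\eta r\le a\le r$. Let $m'$ be supported in $B$ and equal to $m$ outside $B(x,a)$, and let $\Psi'$ be its model. At distance $\rho\ge Ca$ from $x$,*
$$|\Psi^{-1}\Psi'-1|\lesssim(r/a)^{1/200}(a/\rho)^{0.9}.$$

*Proof.* Lemmas 2.1 and 2.6(ii) give $\operatorname{osc}_{B(x,2Ca)}h_{\psi'_e}\lesssim a(r/a)^{0.01}$ for $|e|=1$. By (R3) and (b), $|\Psi^{-1}\Psi'|\lesssim(r/a)^{1/200}$ outside $B(x,Ca)$.

Let $M(\rho)$ be the supremum of $|\Psi^{-1}\psi_e'-e|$ outside $B(x,\rho)$. Apply Lemma 2.4(ii) on the annulus of radii $\rho$ and $\theta^{-3}\rho$, and expand $\Phi$ in a Laurent series. This shows that $\Psi^{-1}\psi'_e-e$ has oscillation $O(\theta M(\rho))$ on the circle of radius $\rho/\theta$. By (b), its value $0$ at infinity lies in the convex hull of its values on that circle. Hence $M(\rho/\theta)\le\theta^{0.9}M(\rho)$, and we iterate. ∎

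### 2.5 The Green's function

For $v\in\mathbf C$, let $\chi=G(\cdot,z)v$ be the unique solution of $\mathcal D\chi=v\delta_z$ that vanishes at infinity. We have $G(x,z)^T=-G(z,x)$. For $m=0$, the Green's function is $G_0(x-z)$, where $G_0(x)v=\bar v/(2\pi ix)$. By (2.1), for every solution $\varphi$ on a disc around $z$,
$$\oint\operatorname{Re}(\varphi\chi\,dz)=\varphi(z)\cdot v .\tag{2.6}$$
The function $h_\chi$ is single-valued, since its period at infinity vanishes. Let $A(\rho)$ be its oscillation on $\{|x-z|\ge\rho\}$. By the maximum principle, this is also its oscillation on the circle $|x-z|=\rho$.

**Lemma 2.9.** *(i) There are $\theta,\tau_1>0$ such that the following holds. Suppose that, on the annulus $\rho<|x-z|<\theta^{-9}\rho$, the mass agrees with a mass whose model $\tilde\Psi$ satisfies (R2) and (R3) at scales $\rho$ and above, with $\tau\le\tau_1$. Let $\Psi'$ be a matrix solution on $B(z,\theta^{-9}\rho)$ with $|\tilde\Psi^{-1}\Psi'-1|\le\tau_1$ on the annulus. Then*
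$$(\rho/\theta)A(\rho/\theta)\le C|\Psi'(z)^Tv|^2+\theta\,\rho A(\rho).\tag{2.7}$$

*(ii) Suppose that $\Psi$ is $\kappa^{96}$-flat on $B(z,\rho/\kappa)$, with $\kappa$ small. Suppose that $|\Psi^{-1}\chi|\le M/|x-z|$ for $\kappa\rho<|x-z|<\rho/\kappa$. Then, for $|x-z|=\rho$,*
$$\Psi(x)^{-1}\chi(x)=G_0(x-z)\Psi(z)^Tv+O(\kappa M/\rho).$$

*Proof.* Take $z=0$ and $\rho=1$.

(i) Normalise $A(1)=1$. By (R3), $|\tilde\Psi^{-1}\chi|\lesssim|x|^{-1/2}$ for $2\le|x|\le\theta^{-9}/2$. Let $\Phi$ be the approximation given by Lemma 2.4. By (2.6), its residue $a_{-1}$ is $O(|\Psi'(0)^Tv|)$, up to an error that vanishes with $\tau_1$. On $|x|=1/\theta$, its Laurent series gives $\Phi=a_{-1}/x+O(\theta^2)$. Hence $A(1/\theta)\lesssim\theta|a_{-1}|^2+\theta^3$ once $\tau_1$ is small, which proves (2.7).

(ii) Here $\delta'=\kappa^3$. The function $x\Phi(x)$ is $O(M)$ for $2\kappa<|x|<1/(2\kappa)$. On the unit circle it therefore equals the residue of $\Phi$ up to $O(\kappa M)$. By (2.6), this residue is $\overline{\Psi(0)^Tv}/(2\pi i)+O(\kappa M)$. ∎

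## 3 Bounds on the random models

In this section $m=\sqrt g\,\xi_1$. Its restrictions to sets at distance more than $2$ are independent. We put
$$s(r)=(g^{-1}+\log^+r)^{-1/2},$$
and note that $s(r')\asymp s(r)$ whenever $r'/r$ lies between two fixed powers of $s(r)$. Let $\mathcal U$ be the class of differences of two convex sets. It is stable under intersection with discs.

We use the Gaussian Poincaré inequality [Pis86] in the form
$$\|F-\mathbb EF\|_{L^p(\mathbb P)}\lesssim\sqrt{pg}\,\big\|\,\|\nabla_mF\|_{L^2}\big\|_{L^p(\mathbb P)},\qquad p\ge2 .\tag{3.1}$$

The constants are chosen in the following order: a small exponent $c_0$, a large exponent $P$, and then $g_0$. Exponents denoted by $c$ or $C$ do not depend on $P$.

**Proposition 3.1.** *For all $U\in\mathcal U$ and every disc $B$ of radius $r$,*
$$\mathbb P\big(B\text{ is not }s(r)^{c_0}\text{-good for }m\mathbf 1_U\big)\le s(r)^P.$$

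**Proposition 3.2.** *Let $B$ have radius $r$ and let $x\in B/2$. For $p\in\{1,2,3,4\}$,*
$$\mathbb E\big(\det\Psi^B(x)\big)^p\asymp(1+g\log^+r)^{-p/2},\qquad\mathbb E|\Psi^B(x)|^2\asymp(1+g\log^+r)^{1/2}.$$
*Moreover $\|\Psi^B(x)\|_{L^{200}(\mathbb P)}\le s(r)^{-C}$.*

Write $(\mathrm F_R)$ for the statement of Proposition 3.1 restricted to $r\le R$. If $r\le g^{-1/4}$, then $\|m\|_{L^\infty(B)}r\le g^{1/5}$ outside an event of probability smaller than any power of $g$. So $(\mathrm F_R)$ holds for $R=g^{-1/4}$.

In Subsection 3.1 we show that $(\mathrm F_R)$ implies Proposition 3.2 for $r\le R$. In Subsection 3.2 we show that $(\mathrm F_{R/2})$ implies $(\mathrm F_R)$. Together, these prove both propositions.

### 3.1 The moments

We assume $(\mathrm F_R)$ and take $x=0$. Define
$$r_0=1,\qquad s_i=s(r_i),\qquad\Lambda_i=s_i^{-100},\qquad r_{i+1}=\Lambda_ir_i .$$
Let $B_i=B(0,r_i)$ and $F_i=\Psi^{B_i}(0)$. The symbol $\tau_i$ denotes a power $s_i^c$, where $c>0$ may decrease from line to line. For each $c>0$, the sum $\sum_is_i^{2+c}$ tends to $0$ with $g$.

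Suppose first that $r<4r_1$. Outside an event of probability $g^{P/4}$, the disc $B$ is regular down to radius $g$ and $|m|\le1$ on $B$. Then $\Psi^B(0)=\pm1+O(\tau_0)$ by (R1). In all cases,
$$|\Psi^B(0)|^2\lesssim(1+r)\big(1+\|m\|_{L^\infty(B_0)}\big)\tag{3.2}$$
by (2.2) and Lemma 2.1. This proves the proposition for such $r$. We now let $4r_n\le r<4r_{n+1}$ and argue by induction on $n\ge1$.

*Step 1: factorisation.* For $i\ge1$, set
$$A_i=B_i\setminus3B_{i-1},\qquad A_i'=B_{i+1}\setminus3B_{i-1}.$$
Let $E_i$ be the event that $B_i$ is regular for $m\mathbf 1_{A_i}$ and $B_{i+1}$ is regular for $m\mathbf 1_{A_i'}$, with parameters $(2s_i^{c_0},\Lambda_i^{-4})$. A union bound gives $\mathbb P(E_i^c)\le s_i^{P/2}$. On $E_i$, both $\Psi^{A_i}(0)$ and $\Psi^{A_i'}(0)$ equal $\pm1+O(\tau_i)$, by (R1) applied to a net disc in the hole.

Let $\mathcal N$ be a smooth, even map on matrices that commutes with conjugation by $O(2)$ and takes values within $1/10$ of the identity. We choose it so that $\mathcal N(F)=F$ near $1$, and $\mathcal N(F)=1$ outside a slightly larger neighbourhood of $\pm1$. Put
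$$M_i=\mathcal N\big(\Psi^{A_i}(0)\big)^{-1}\mathcal N\big(\Psi^{A_i'}(0)\big).$$
Let $\xi^{(i)}$ be the restriction of $\xi$ to $r_{i-1}+1\le|x|<r_i+1$. Then $M_i$ and $E_i$ are determined by $(\xi^{(i)},\xi^{(i+1)})$.

We claim that, on $E_i$,
$$F_i^{-1}F_{i+1}=\pm M_i+O(s_i^{30}),\tag{3.3}$$
and that every solution $\varphi$ on $B_{i+1}$ satisfies
$$|F_{i+1}^{-1}\varphi(0)|^2\lesssim r_{i+1}^{-1}\operatorname{osc}_{B_{i+1}}h_\varphi .\tag{3.4}$$

Indeed, for $|x|\ge\rho:=r_i\Lambda_i^{-1/2}$, Lemma 2.8 gives
$$\Psi^{B_i}=\Psi^{A_i}\big(1+O(\Lambda_i^{-0.4})\big),\qquad\Psi^{B_{i+1}}=\Psi^{A_i'}\big(1+O(\Lambda_i^{-0.4})\big).\tag{3.5}$$
The matrix $(\Psi^{A_i})^{-1}\Psi^{A_i'}$ is bounded on $B_i/2$ by (R1). By Lemma 2.4(i) and (R2), its oscillation on $B(0,\rho)$ is $O(\Lambda_i^{-0.4})$. Hence $(\Psi^{B_i})^{-1}\Psi^{B_{i+1}}=\pm M_i+O(\Lambda_i^{-0.4})$ on the circle $|x|=\rho$, and (b) gives (3.3). Similarly, (3.4) follows from (3.5), from (R3) on the circle of radius $r_{i+1}/2$, and from (b).

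*Step 2: the increments.* Write $M_i=e^{\ell_i}N_i$ with $\det N_i=1$, and let $\beta_i$ be the antilinear coefficient of $N_i$. Set
$$\Omega_i=\exp\Big(2\sum_{1\le j<i}\mathbb E\ell_j\Big),\qquad u_i^2=g\,\Omega_i^2\log\Lambda_i .$$
Note that $\Omega_{i+1}/\Omega_i=1+O(\tau_i)$. Our induction hypothesis has two parts.

- The first four moments of $\det\Psi^D$ on $D/2$ are comparable to the corresponding powers of $\Omega_j$, for discs $D$ of radius in $[4r_j,4r_{j+1})$ with $j<n$.
- We have $s_i^{2+\gamma}\le g\Omega_i^2\le s_i^{2-\gamma}$ for $i<n$. Here $\gamma>0$ is fixed and small enough that $\sum_i(u_i^3+\tau_iu_i^2)\to0$ with $g$.

Let $1\le i<n$. Let $\Psi$ be the model associated with $A=A_i$ or $A=A_i'$, and put $F=\Psi(0)$. On $E_i$, this model is $O(\tau_i)$-flat on all discs centred at $0$. For the discs inside the hole, this holds because $\Psi$ is holomorphic and close to $\pm1$ there.

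Apply Lemma 2.9(ii) at every radius, with $M=\sup_x|x|\,|\Psi^{-1}\chi|<\infty$. It first gives $M\lesssim|v|$, and then
$$G(x,0)=\Psi(x)\big(G_0(x)+O(\tau_i/|x|)\big)F^T .$$
We have $\dot F=-\int G(0,x)\,i\dot m(x)\Psi(x)\,dx$ and $\Psi^Ti\Psi=\omega i$. Therefore, for $|e|=1$,
$$F^{-1}\dot F\,e=-\int_A\omega(x)\,\dot m(x)\Big(\frac{\bar e}{2\pi x}+O\Big(\frac{\tau_i}{|x|}\Big)\Big)dx .\tag{3.6}$$
The main term is traceless.

At distance more than $r_{i-1}/\Lambda_i$ from $\partial A$, (R1) gives $\omega(x)=(1+O(\tau_i))\det\Psi^D(x)$. Here $D\subset A$ is a net disc of radius comparable to $r_{i-1}/\Lambda_i$, to which the induction hypothesis applies. The remaining boundary layer contributes $O(\Lambda_i^{-1})$ to $\int\omega^2|x|^{-2}$. This follows from (R2), because $\omega^2$ is bounded by the Jacobian of $Y$.

Off $E_i$, we have $\|\nabla_mM_i\|_{L^2}\le\Lambda_i^C$. Indeed $\psi_e^2=2\partial h_{\psi_e}$ is holomorphic in the hole, so Proposition 2.3 bounds $\dot F$ wherever $\mathcal N$ is not constant. Now (3.1) yields
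$$\|\ell_i-\mathbb E\ell_i\|_{L^4(\mathbb P)}\lesssim\tau_iu_i,\qquad\|N_i-\mathbb EN_i\|_{L^4(\mathbb P)}\lesssim u_i .\tag{3.7}$$
By symmetry, $\mathbb EN_i$ is a multiple of the identity. Since $\det N_i=1$, it equals $1+O(u_i^2)$.

Let $I$ be an interval of indices of bounded length. We claim that
$$\mathbb E\Big|\sum_{i\in I}\beta_i\Big|^2\asymp\sum_{i\in I}u_i^2 ,\tag{3.8}$$
with constants that do not depend on this length once $g$ is small. The upper bound follows from (3.7) and independence.

For the lower bound we keep only the first Wiener chaos. Let $i\in I$ and $4r_i<|x|<r_{i+1}/2$. By (3.6), the derivative of $\beta_i$ with respect to $m(x)$ is $-\omega(x)(1+O(\tau_i))/(2\pi x)$ on $E_i$. The derivative of $\beta_{i+1}$ is $O(\tau_i\omega(x)/|x|)$ on $E_{i+1}$, because its two main terms cancel. The other $\beta_j$ do not depend on $m(x)$. Since $\mathbb E\det\Psi^D(x)\asymp\Omega_i$, this annulus contributes at least $cg\Omega_i^2\log\Lambda_i$ to the variance. This proves (3.8).

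*Step 3: products of the increments.* Put
$$v_i=2\,\mathbb E|\beta_i|^2+4\operatorname{Re}\mathbb E\beta_{i-1}\bar\beta_i ,\qquad\beta_0=0 .$$
Consider the multiplicative maps $\pi(F)=(\det F)^aF^{\otimes q}$, with $2a\in\{0,\dots,4\}$ and $q\le100$. For an interval $I$ of indices, let $M_I$ be the ordered product of the $M_i$. We claim that
$$\mathbb E|\pi(M_I)|^2\asymp\prod_{i\in I}e^{2(2a+q)\mathbb E\ell_i+qv_i}\qquad\text{if }q\in\{0,1\}.\tag{3.9}$$
For $q\ge2$, the upper bound holds with $Cu_i^2$ in place of $qv_i$.

To see this, remove the factors $e^{\mathbb E\ell_i}$. The Gram matrix of the partial product then evolves linearly, as $Q_i=(1+L_i)Q_{i-1}$. The operator $L_i$ is bounded and depends on $(\xi^{(i)},\xi^{(i+1)})$. It satisfies $\|L_i\|_{L^3(\mathbb P)}\lesssim u_i$ and $|\mathbb EL_i|\lesssim u_i^2$. By induction, in $L^3(\mathbb P)$,
$$\mathbb E[Q_i\mid\xi^{(i+1)}]=\big(1+\mathbb E[L_i\mid\xi^{(i+1)}]\big)\mathbb EQ_{i-1}+O(u_i^2)\,|\mathbb EQ_{i-1}| .$$
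Consequently,
$$\mathbb EQ_{i+1}=\big(1+\mathbb EL_{i+1}+\mathbb E[L_{i+1}L_i]\big)\mathbb EQ_i+O(u_i^3)\,|\mathbb EQ_i| .$$
This gives the upper bound for every $q$.

If $q\le1$, then $\mathbb EQ_i$ is scalar by symmetry. By (3.7), the terms involving $\ell_i-\mathbb E\ell_i$ or $\ell_{i+1}-\mathbb E\ell_{i+1}$ are $O(\tau_iu_i^2)$. For $q=1$, the other terms sum to
$$\mathbb E|N_iN_{i+1}|^2-\mathbb E|N_i|^2=v_{i+1}+O(u_i^3),$$
since $|N_i|^2=1+2|\beta_i|^2$. The errors are summable, and (3.9) follows.

*Step 4: the bad scales.* Write $\Psi^B(0)=T_0T_1\cdots T_n$, where
$$T_0=F_1,\qquad T_i=F_i^{-1}F_{i+1}\ \ (1\le i<n),\qquad T_n=F_n^{-1}\Psi^B(0).$$
Put $M_0=M_n=1$. Let $E_0$ be the event used for $r=r_1$ at the beginning of this subsection. Define $E_n$ as in Step 1, with $B$ in place of $B_{n+1}$. Then $T_i=\pm1+O(\tau_i)$ on $E_i$ for $i\in\{0,n\}$.

Suppose that $E_i,\dots,E_j$ is a maximal run of failing events. By (3.4) and Lemma 2.1,
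$$|T_i\cdots T_j|^2\lesssim r_{j+1}/r_i .$$
If $i=0$, we use (3.2) instead and get the extra factor $1+\|m\|_{L^\infty(B_0)}$.

We expand the product around $M_1\cdots M_{n-1}$, treating each maximal run as a single factor. For a suitable choice of sign,
$$\big|\pi(\pm\Psi^B(0))-\pi(M_1\cdots M_{n-1})\big|\le\sum_{\emptyset\ne S\subset\{0,\dots,n\}}\ \prod_{i\in S}\varepsilon_i\prod_I|\pi(M_I)| .$$
Here $I$ ranges over the components of the complement of $S$, and
$$\varepsilon_i=Cs_i^{30}+\Lambda_i^C\mathbf 1_{E_i^c}.$$
For $i\in\{0,n\}$, the term $s_i^{30}$ is replaced by $\tau_i$. For $i=0$, the second term carries a power of the extra factor above.

Delete the end indices of each $I$, at the cost of a constant per element of $S$. The remaining products are then independent of each other and of $(\varepsilon_i)_{i\in S}$. Separating even and odd indices gives
$$\Big\|\prod_{i\in S}\varepsilon_i\Big\|_{L^2(\mathbb P)}\le\prod_{i\in S}\|\varepsilon_i\|_{L^4(\mathbb P)} .$$
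The $L^2(\mathbb P)$ norm of the whole sum is therefore at most the square root of the right side of (3.9) for $I=\{1,\dots,n-1\}$, multiplied by
$$C\Big(\prod_i\big(1+C\|\varepsilon_i\|_{L^4(\mathbb P)}\big)-1\Big).$$
For $P$ large, this factor tends to $0$ with $g$. With $V_n=\sum_{i<n}v_i$ and $\omega=\det\Psi^B$, we obtain at every point of $B/2$
$$\mathbb E\,\omega^p\asymp\Omega_n^p,\qquad\mathbb E|\Psi^B|^2\asymp\Omega_ne^{V_n},\qquad\mathbb E\,\omega|\Psi^B|^2\asymp\Omega_n^2e^{V_n}.\tag{3.10}$$

*Step 5: conservation of area.* The integral of $\omega|\Psi^B|^2$ over $B/2$ is the area of $Y(B/2)$. This area is always $O(r^2)$, and it is comparable to $r^2$ when $B$ is good. Hence
$$\Omega_n^2\,e^{V_n}\asymp1 .$$

Over an interval $I$, we have $\sum_Iv_i=2\,\mathbb E|\sum_I\beta_i|^2+O(\max_Iu_i^2)$. If the length of $I$ is a large absolute constant, (3.8) shows that the increment of $V$ over $I$ is comparable to
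$$\sum_Iu_i^2\asymp g\,e^{-V}\sum_I\log\Lambda_i .$$
The increment of $e^V$ is therefore comparable to that of $g\log r_i$. Summing over consecutive intervals gives
$$\Omega_n^{-2}\asymp e^{V_n}\asymp1+g\log r_n ,\qquad\sum_{i<n}u_i^2\lesssim1+\log(1+g\log r_n).$$
The constants are absolute, so the induction hypothesis is recovered when $g$ is small. Together with (3.10), and with the upper bound for $q=100$, this proves Proposition 3.2 for $r\le R$. ∎

### 3.2 Flatness

We assume $(\mathrm F_{R/2})$, with $R\ge g^{-1/4}$. Consider a disc $B$ whose radius is at most $R$ and at least $g^{-1/4}$, and let $s$ be the value of $s(\cdot)$ at that radius. We rescale $B$ to the unit disc and assume $U\subset B$. All the discs used below are much larger than the range of dependence of $m$. Put $r=s^{1/10}$.

*Step 1: Hölder continuity.* Fix a point $x$. The events that $(x,\theta^j)$ is clean, as witnessed by net discs, are independent for values of $j$ that differ by at least $3$. Each fails with probability $O(s^P)$.

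Take a union bound over a net of points $x$ of mesh $r/10$. Outside an event of probability $s^{3P}$, at most ten of the radii $\theta^j\in[r,1/2]$ fail at each of these points. By Lemma 2.6(ii), every solution on a disc $B(x,\rho')$ with $|x|\le2$ then satisfies
$$\operatorname{osc}_{B(x,\rho)}h_\varphi\lesssim(\rho/\rho')^{0.99}\operatorname{osc}_{B(x,\rho')}h_\varphi,\qquad r\le\rho\le\rho'\le1 .\tag{3.11}$$

*Step 2: concentration.* Cover $B$ by the discs $D/2$, where $D$ ranges over net discs of radius comparable to $r$. Outside a further event of probability $O(s^{3P})$, the following two properties hold.

First, the discs $D$ that are not good are contained in three discs of radius $O(r)$. This follows from independence and a union bound.

Second,
$$\sum_{D\cap U\ne\emptyset}\int_{D/2}(\det\Psi^D)^2\lesssim s^2/g+r^{1/2}.\tag{3.12}$$
Indeed, each term is $O(r^2)$ by Lemma 2.1, and $O(1/r)$ discs meet $\partial U$. For the discs inside $U$, the mean of each term is $O(r^2s^2/g)$ by Proposition 3.2. Hoeffding's inequality, applied to a bounded number of independent families, gives (3.12).

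We now bound the quantity $W$ of Proposition 2.3. Fix $e$ and $x$. By Lemma 2.2 and (3.11), the set $\{|h-h(x)|\le r^{1/4}\}$ and the three exceptional discs together contribute $O(r^{1/8})$.

Let $D$ be a good disc such that $D/2$ contains a point where $|h-h(x)|>r^{1/4}$. By (3.11), the disc of radius $r^{0.3}$ around this point avoids the arc $\gamma$. Lemma 2.2 and (3.11) then give
$$\operatorname{osc}_Dh_{\varphi_x}\lesssim r^{0.69},\qquad\operatorname{osc}_Dh\lesssim r^{0.99}.$$
By (2.5), $|\psi_e\wedge\varphi_x|\lesssim r^{-0.16}\det\Psi^D$ on $D/2$. Using (3.12), we find
$$gW\lesssim r^{1/8}+r^{-0.32}(s^2+r^{1/2})\lesssim s^{1/80}.$$
On the exceptional events we still have $W\lesssim1$.

Normalise $X(0)=0$ and apply (3.1) with $p=480P$. This gives $\|X(x)-\mathbb EX(x)\|_{L^p(\mathbb P)}\lesssim_Ps^{1/160}$. Markov's inequality on a net of mesh $r$, together with (3.11), now yields
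$$\mathbb P\Big(\sup_{2B}|X-\mathbb EX|>C\kappa\Big)\le s^{1.4P},\qquad\kappa:=s^{1/320}.\tag{3.13}$$
The same argument applies to discs of any radius in $[s^{1/10},1]$.

*Step 3: the mean.* The symmetry $m\to-m$ gives $\mathbb Et=0$. Let $\bar Y=\mathbb EY$. By (3.11) and Lemma 2.1, its oscillation on discs of radius $\rho\ge r$ is $O(\rho^{0.99})$.

Put $\kappa'=\kappa^{1/32}$ and $\rho=\sqrt{\kappa'}$. Let $D=B(x,\rho)\subset2B$ be contained in $U$ or disjoint from it. Let $(Y^D,t^D)$ be the surface of $m\mathbf 1_{U\cap D}$, normalised to vanish at $x$. By rotation invariance,
$$\mathbb EY^D(x+y)=\phi(|y|)\,y/|y|$$
for some function $\phi$. Choose one realisation for which $D$ is good and the concentration bound in (3.13) holds for both $B$ and $D$. The model of $D$ is then $O(\kappa)$-flat in the coordinate $\zeta=Y^D$.

By (2.5) and Lemma 2.1, the coefficient of $\psi_e$ relative to this model is $O(\rho^{-1/2})$ on $D/2$. Lemma 2.4 approximates it by $e\Phi_++\bar e\Phi_-$, where $\Phi_\pm$ are holomorphic in $\zeta$. Up to additive constants and errors $O(\kappa')$,
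$$Y=\int\Phi_+^2\,d\zeta+\overline{\int\Phi_-^2\,d\zeta},\qquad t=2\operatorname{Re}\int\Phi_+\Phi_-\,d\zeta .$$
Since $t=O(\kappa)$, we get $|\Phi_+\Phi_-|\lesssim\kappa'/\rho$. Since both models have positive determinant, $|\Phi_-|\le|\Phi_+|+O(\kappa'\rho^{-1/2})$. Hence $|\Phi_-|^2\lesssim\kappa'/\rho$.

It follows that, for $|y|\le\rho/20$, $\bar Y(x+y)$ is a holomorphic function of $\phi(|y|)y/|y|$, up to an error $O(\kappa')$. Let $\chi_\rho$ be a radial mollifier supported in $B(0,\rho/20)$. The function $\bar\partial\chi_\rho$ has angular frequency $+1$, so it annihilates every such holomorphic function. Therefore
$$|\bar\partial(\chi_\rho*\bar Y)(x)|\lesssim\kappa'/\rho=\rho .$$

Within distance $\rho$ of $\partial U$, which is a set of area $O(\rho)$, we use the bound $O(\rho^{-0.01})$ given by Hölder continuity.

For $|x|\ge3/2$ we have $|\bar\partial\bar Y|\le\mathbb E|\beta|^2\lesssim\kappa|x|^{-2}$. Indeed $|\beta|^2\le|\alpha\beta|=|\partial t|$ on the circle of radius $3/2$, and $x\beta(x)$ is bounded and holomorphic outside it.

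The Cauchy transform of $\bar\partial(\chi_\rho*\bar Y)$ is thus $O(\rho^{0.3})$. Liouville's theorem gives $\operatorname{osc}_{2B}(\bar Y-z)\lesssim\rho^{0.3}$. Here $\rho^{0.3}$ is an absolute power of $s$, and we define $c_0$ to be half its exponent. By (3.13), the model of $B$ is $s^{c_0}$-flat on $2B$ outside an event of probability $s^{1.4P}$.

*Step 4: the bound (2.5).* Cover each of the circles of radii $0.65$, $0.75$ and $0.85$ by discs $D/3$, where $D$ has radius $1/100$. The three families are independent. Outside an event of probability $O(s^{3P})$, one family consists only of good discs.

Let $\varphi$ be a solution on $B$ with $\operatorname{osc}_Bh_\varphi=1$. Lemma 2.6(i), the bound (2.5) for the small discs, and (b) give $|f|\le C(C_0)$ on $0.65B$. Lemma 2.4(ii) and Cauchy's estimates improve this to
$$\sup_{B/2}|f|^2\le C_*+C(C_0)\,s^{c_0/32},$$
where $C_*$ is absolute. We fix $C_0\ge2C_*$, large enough for the remark after Definition 2.5 to hold. Then (2.5) holds for $B$ when $g$ is small.

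The total probability of failure is less than $s^P$, which proves $(\mathrm F_R)$. ∎

## 4 The Dirac hamiltonian

The field $\sqrt g\,\xi_\epsilon$ has the law of $\epsilon^{-1}m(\cdot/\epsilon)$. Section 3 therefore applies, with radii multiplied by $1/\epsilon$. In particular, Proposition 3.2 gives the bounds on $Z:=Z_\epsilon$ in Theorem 1.

From now on $g$ is fixed, $\epsilon\downarrow0$ and $s=s(1/\epsilon)$. We let $\Psi$ and $G$ be the model and the Green's function of $\sqrt g\,\xi_\epsilon\mathbf 1_{B(0,|\log\epsilon|)}$. We let $B$ be a fixed disc, on which constants may depend. Since $i\mathcal H_\epsilon$ is the complexification of $\mathcal D$, we may work with $\mathcal D$. We write $\mathcal D_0$ for the free operator.

### 4.1 The Green's function

**Lemma 4.1.** *There is an exponent $C_1\ge1$ such that, for $x,z\in B$, $|v|=1$ and $\rho\le1$, the random variables*
$$|\Psi(x)|^2,\qquad\rho A(\rho),\qquad|x-z|\,|G(x,z)|$$
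*have $L^{16}(\mathbb P)$ norms $O(s^{-C_1})$.*

*Proof.* The first bound is Proposition 3.2. For the others we return to the units of Section 3 and centre the construction of Subsection 3.1 at $z$.

For $\rho\le c/(1+\|m\|_{L^\infty(B(z,1))})$, Lemma 2.9(i) applies with the model of a small disc around $z$, which is close to $1$. Since $\rho A(\rho)$ is bounded near $0$, we get $\rho A(\rho)\lesssim1$ at these radii. Hence $\rho A(\rho)\lesssim1+\|m\|_{L^\infty(B(z,1))}$ for all $\rho\le1$.

Put $a_i=r_iA(r_i)$. We always have $a_{i+1}\le\Lambda_ia_i$. On $E_i$, by (3.5), we may iterate (2.7) with $\tilde\Psi=\Psi^{A_i'}$ and $\Psi'=\Psi^{B_{i+1}}$. Thus
$$a_{i+1}\le C|F_{i+1}|^2+\eta_ia_i,\qquad\eta_i=\Lambda_i^{-1/2}\mathbf 1_{E_i}+\Lambda_i\mathbf 1_{E_i^c}.$$
The $\eta_i$ are one-dependent, and their $L^{200}(\mathbb P)$ norms are at most $1/2$. By Proposition 3.2, $\|a_n\|_{L^{32}(\mathbb P)}\le s^{-C}$. Monotonicity of $A$ then gives the second bound.

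Now centre the construction at $x$, and let $\varphi$ be a solution on $B(x,r_n)$. Apply (3.4) at the largest index $j\le n$ for which $E_{j-1}$ holds, or (2.2) if there is no such $j\ge2$. This gives
$$|\varphi(x)|^2\le\mathcal A_n\,r_n^{-1}\operatorname{osc}_{B(x,r_n)}h_\varphi ,$$
where
$$\mathcal A_n\lesssim\sum_{j=1}^{n}\big(|F_j|^2+r_1(1+\|m\|_{L^\infty(B_0)})\big)\prod_{j\le i<n}\Lambda_i\mathbf 1_{E_i^c}.$$
As before, $\|\mathcal A_n\|_{L^{32}(\mathbb P)}\le s^{-C}$. We apply this to $\varphi=G(\cdot,z)v$, with the largest $n$ such that $r_n\le|x-z|/2$. At shorter distances we use (2.2) directly. Combined with the bound on $A$, this proves the third estimate. ∎

Let $\|\cdot\|_{S_4}$ denote the Schatten norm. Suppose that a random kernel on $B\times B$ has $L^4(\mathbb P)$ norm at most $a\,|x-z|^{-1}\mathbf 1_{|x-z|\le\rho}$. Hölder's inequality, applied to the fourfold integral that defines $\|\cdot\|_{S_4}^4$, gives
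$$\mathbb E\|\cdot\|_{S_4}^4\lesssim a^4\rho^2 .\tag{4.1}$$
The same argument with eight factors gives
$$\mathbb E\|\mathbf 1_BG\mathbf 1_B\|_{S_4}^8\lesssim s^{-8C_1}.\tag{4.2}$$

**Proposition 4.2.** *Let $\eta=s^{100C_1}$. If $P$ is large enough, the following hold outside an event of probability $O(s^{20C_1})$.*

1. *On every square of a grid of mesh $\eta$ that meets $2B$, the average of $\Psi^T\Psi$ is $Z(1+o(1))$ times the identity.*
2. *In operator norm, $\mathbf 1_B(G-\Psi G_0\Psi^T)\mathbf 1_B=o(Z)$. The part of $\mathbf 1_B\Psi G_0\Psi^T\mathbf 1_B$ where $|x-z|\le\rho$ has norm $Z(O(\rho)+o(1))$.*
3. *The model $\Psi$ is $s^c$-flat on all discs of radius at least $\eta$. Every solution $\varphi=\Psi f$ on $B$ satisfies $\sup_{B/2}|f|\lesssim Z^{-1/2}\|\varphi\|_{L^2(B)}$.*

*Proof.* By Proposition 3.1, outside an event of probability $s^{P/2}$, the disc $B(0,|\log\epsilon|)$ is regular down to radius $\eta^{10}$. This gives the flatness in (3).

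(1) Fix $x$. By (R1) and Lemma 2.6(i), outside an event of probability $O(s^{P/2})$,
$$\Psi(x)=\Psi^{B(x,\eta^3)}(x)\,(\pm1+O(s^c)).$$
The same holds with $B(x,1)$ in place of $B(x,\eta^3)$. The exceptional events are negligible in $L^2(\mathbb P)$, by Hölder's inequality and Proposition 3.2.

The Gram matrices of $\Psi^{B(x,\eta^3)}(x)$ form a stationary field whose range of dependence is $O(\eta^3)$. Their mean is scalar by symmetry, and it equals $Z(1+o(1))$. Chebyshev's inequality and a union bound over the squares prove (1).

(2) By (4.1), the parts of $G$ and of $\Psi G_0\Psi^T$ where $|x-z|\le\eta$ are $o(1)$ with the required probability.

Fix $x,z$ with $|x-z|\ge\eta$. By Lemma 4.1, $\eta^5A(\eta^5)\le\eta^{-1}$ outside an event of probability $\eta^{15}$. Iterating (2.7) with $\tilde\Psi=\Psi'=\Psi$ then gives $\rho A(\rho)\lesssim1+|\Psi(z)|^2$ for all $\rho\ge\eta^2$. By (R3) and Lemma 2.9(ii),
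$$\big|G(x,z)-\Psi(x)G_0(x-z)\Psi(z)^T\big|\lesssim s^c\,\frac{|\Psi(x)|\,(1+|\Psi(z)|)}{|x-z|}.$$
The part of the kernel on which this bound fails is negligible, by Lemma 4.1 and (4.1).

By (1) and Schur's test, the kernel $|\Psi(x)|(1+|\Psi(z)|)\,|x-z|^{-1}\mathbf 1_{\eta\le|x-z|\le\rho}$ has norm $O(Z\rho)$. This proves both claims.

(3) The maximum principle and $|\nabla h_\varphi|=|\varphi|^2$ give $\operatorname{osc}_{0.95B}h_\varphi\lesssim\|\varphi\|_{L^2(B)}^2$. Hence $\sup_{0.9B}|f|\lesssim\|\varphi\|_{L^2(B)}$ by (R3).

Let $1/2\le\lambda<\lambda'\le0.9$, and let $\Phi$ be the holomorphic approximation of $f$ on $\lambda'B$. By (1), the $L^2$ norm of $\Phi$ on a slightly smaller disc is
$$O\big(Z^{-1/2}\|\varphi\|_{L^2(B)}+s^c\sup_{\lambda'B}|f|\big).$$
The mean value inequality gives the same bound for $\sup_{\lambda B}|f|$. Since $Z\lesssim s^{-1}$, a bounded number of iterations proves (3). ∎

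### 4.2 Convergence of the operator

*Proof of Theorem 1.* It remains to prove (1.1) and (1.2). We may assume that $u$ belongs to the real subspace and is supported in $B/4$. We work on the event of Proposition 4.2.

Let $\mathcal S\subset L^2(B)$ be the closed subspace of solutions on $B$, and put $w=J_\epsilon\mathcal D_0u$. Let $\varphi=\Psi f\in\mathcal S$, and let $\Phi$ approximate $f$ on $B/2$. By parts (1) and (3) of the proposition,
$$\langle\varphi,w\rangle=Z^{1/2}\int\Phi\cdot\mathcal D_0u+o(\|\varphi\|_{L^2(B)}).$$
The integral vanishes because $\Phi$ is holomorphic. The projection $w'$ of $w$ on the orthogonal complement of $\mathcal S$ in $L^2(B)$ therefore satisfies $\|w-w'\|_{L^2}=o(1)$.

Set $u_\epsilon=Z^{-1}Gw'$. For $y\notin\bar B$, the rows of $G(y,\cdot)$ belong to $\mathcal S$. So $u_\epsilon$ is supported in $\bar B$. It belongs to $H^1$, and
$$Z\mathcal Du_\epsilon=w'=J_\epsilon\mathcal D_0u+o(1).$$
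By part (2), in $L^2(B)$,
$$u_\epsilon=Z^{-1/2}\,\Psi\,G_0\big(Z^{-1}\Psi^T\Psi\,\mathcal D_0u\big)+o(1).$$
Away from the diagonal, part (1) allows us to replace $Z^{-1}\Psi^T\Psi$ by the identity. The contribution of $|x-z|\le\rho$ is $O(\rho)+o(1)$ by part (2). Since $G_0\mathcal D_0u=u$, we get $u_\epsilon=J_\epsilon u+o(1)$. This proves (1.1).

Part (1) also gives $\langle J_\epsilon v,J_\epsilon u\rangle\to\langle v,u\rangle$. Let $\lambda\notin\mathbf R$ and $u=(\mathcal H_0-\lambda)u'$ with $u'\in C_c^\infty$. By (1.1),
$$\|(Z\mathcal H_\epsilon-\lambda)^{-1}J_\epsilon u-J_\epsilon u'\|_{L^2}\to0 .$$
Such functions $u$ are dense in $L^2$, so (1.2) holds for resolvents. The Stieltjes transforms and the total masses of the spectral measures therefore converge in probability. This gives (1.2) for every bounded continuous $F$. ∎

### 4.3 The density of states

*Proof of Theorem 2.* Let $B$ be the unit disc. Let $\Pi$ be the spectral projection of $Z\mathcal H_\epsilon$ on $[-\lambda,\lambda]$, where $\lambda\in(0,1)$ will be fixed below. Put $n_\epsilon=\pi^{-1}\mathbb E\operatorname{tr}(\mathbf 1_B\Pi\mathbf 1_B)$. By scaling,
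$$n_\epsilon=\epsilon^{-2}N(\lambda\epsilon/Z_\epsilon).$$
Since $Z_\epsilon\asymp|\log\epsilon|^{1/2}$ and $N$ is monotone, it suffices to show that $n_\epsilon\asymp1$.

For the lower bound, take $u\ne0$ in $C_c^\infty(B)$. Take a continuous function $F$ with $0\le F\le\mathbf 1_{[-\lambda,\lambda]}$ and $\langle u,F(\mathcal H_0)u\rangle>0$. Then
$$\operatorname{tr}(\mathbf 1_B\Pi\mathbf 1_B)\ge\frac{\langle J_\epsilon u,F(Z\mathcal H_\epsilon)J_\epsilon u\rangle}{\|J_\epsilon u\|_{L^2}^2},$$
and the right side has a positive limit by (1.2).

We turn to the upper bound, starting with a crude estimate. For a smooth cutoff $\chi$ we have $\chi\Pi=G\,\mathcal D(\chi\Pi)$. Moreover, $\mathcal D(\chi\Pi)$ is the sum of $\chi\Pi(\mathcal D\Pi)$ and of a bounded, compactly supported multiplier times $\Pi$. Using this twice, with nested cutoffs, gives
$$\|\mathbf 1_B\Pi\|_{S_2}\lesssim\|\mathbf 1_{4B}G\mathbf 1_{4B}\|_{S_4}^2 .$$
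By (4.2), the $L^2(\mathbb P)$ norm of $\operatorname{tr}(\mathbf 1_B\Pi\mathbf 1_B)$ is $O(s^{-4C_1})$. In particular $n_\epsilon$ is finite, and the exceptional event of Proposition 4.2 contributes $o(1)$ to it.

On the complementary event, every $\varphi\in H^1(B)$ can be written on $B$ as
$$\varphi=G\mathbf 1_B\mathcal D\varphi+\Psi f ,$$
where $\Psi f$ is a solution. The first term has norm $O(\|Z\mathcal D\varphi\|_{L^2(B)})$. By part (3) and Lemma 2.4(i),
$$|f-f(0)|\lesssim\theta^{0.9}Z^{-1/2}\|\Psi f\|_{L^2(B)}\quad\text{on }\theta B .$$
Let $\Pi_0$ be the orthogonal projection of $L^2(\theta B)$ on the two-dimensional space spanned by the columns of $\Psi$. Using part (1), we obtain
$$\|(1-\Pi_0)\varphi\|_{L^2(\theta B)}^2\lesssim\theta^{3.8}\|\varphi\|^2_{L^2(B)}+\|Z\mathcal D\varphi\|^2_{L^2(B)} .$$

This inequality extends to complex spinors. Summing it over an orthonormal basis of the range of $\Pi$ gives
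$$\operatorname{tr}(\mathbf 1_{\theta B}\Pi\mathbf 1_{\theta B})\le2+C(\theta^{3.8}+\lambda^2)\operatorname{tr}(\mathbf 1_B\Pi\mathbf 1_B).$$
We take expectations and use stationarity:
$$\pi\theta^2n_\epsilon\le2+C(\theta^{3.8}+\lambda^2)\,n_\epsilon+o(1).$$
Choosing $\theta$ small and $\lambda=\theta^2$ yields $n_\epsilon\lesssim1$, which completes the proof. ∎
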